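\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\Chow}{Chow}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title{Quasi-rigidity of Schubert classes in rational homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the subvarieties of a rational homogeneous space $G/P$ whose class is a multiple of a given Schubert class. For every $G/P$ and every Schubert class, we prove that they arise as the transforms of products of arbitrary subvarieties under a bounded family of correspondences. This gives a precise form of Bryant's quasi-rigidity for all Schubert classes in all Lie types. We also prove that the dimension of the Chow variety of the $m$-th multiple grows like $m^\delta$, and we compute the integer $\delta$ from the root system.
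\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Schubert classes of a rational homogeneous space span the extremal rays of its cones of effective cycles. An irreducible subvariety is called \emph{extremal} if its class is a multiple of a Schubert class. When that class is multi-rigid, the subvariety is a Schubert variety. Other classes can have a great many representatives, and the question behind the rigidity problem is to describe them all. We prove a structure theorem that applies to every extremal subvariety of every rational homogeneous space.

This question was studied by Walters \cite{Wa} and Bryant \cite{Br} in Hermitian symmetric spaces. Extremal subvarieties satisfy an overdetermined differential system, which Bryant solved in a number of cases, mostly of small dimension or codimension. The non-rigid solutions turned out to be swept out by rigid subvarieties, a phenomenon he named \emph{quasi-rigidity}. Later work has concentrated on deciding which classes are multi-rigid. Hong \cite{Ho1,Ho2}, Robles and The \cite{RT}, and Robles \cite{Ro} settled this for Hermitian symmetric spaces, where Coskun and Robles \cite{CR} constructed irreducible representatives of all multiples of the other classes. Hong and Mok \cite{HM} and Ding and Li \cite{DL} treated smooth Schubert varieties. Liu, Sheshmani and Yau \cite{LSY} treated partial flag varieties of types A, B and D by examining one essential index at a time. We also work one essential index at a time, but we keep track of what replaces a flag element when it is not rigid.

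Let $G$ be a simply connected semisimple group over $\C$, with opposite Borel subgroups $B,B^-$, positive roots $\Phi^+$, simple roots $\alpha_i$ and Weyl group $W$. Let $P\supset B$ be parabolic, and let $v\neq 1$ be of minimal length in $vW_P$. We write $\sigma_v$ for the class of $\overline{B^-vP}/P$, which has \emph{codimension} $\ell(v)$. An extremal subvariety has \emph{type} $v$ if its class is a multiple of $\sigma_v$.

\subsection{Free correspondences}
Let $M_1,\dots,M_r$ be irreducible projective varieties, $r\geq0$, and let $\Omega\subset G/P\times M_1\times\dots\times M_r$ be closed and irreducible. The \emph{transform} of closed subsets $Y_a\subset M_a$ is
$$\Omega(Y_1,\dots,Y_r):=\mathrm{pr}_{G/P}\bigl(\Omega\cap(G/P\times Y_1\times\dots\times Y_r)\bigr).$$

\begin{Def}\label{free}
The variety $\Omega$, together with integers $0<d_a<\dim M_a$, is a \emph{free correspondence of type $v$} if the following hold.
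\begin{enumerate}
\item $\dim\Omega=\dim G/P-\ell(v)+\sum_a(\dim M_a-d_a)$.
\item For \emph{all} closed $Y_a\subset M_a$ of pure dimension $d_a$, every component of $\Omega(Y_1,\dots,Y_r)$ has codimension at least $\ell(v)$, and every component of codimension $\ell(v)$ is extremal of type $v$.
\item Components of codimension $\ell(v)$ exist whenever each $Y_a$ is a complete intersection of ample divisors on $M_a$.
\end{enumerate}
\end{Def}

\begin{Ex}
Let $1\leq p<n-k$. The $k$-dimensional subspaces of $\C^n$ whose projectivizations meet a variety $Y\subset\PP^{n-1}$ of dimension $n-k-p$ represent a multiple of the special class $\sigma_p$ of $G(k,n)$. This is a free correspondence with $r=1$. Bryant \cite{Br} showed that it produces all representatives when $p=2$.

Now let $Y_1\subset\PP^{n-1}$ and $Y_2\subset(\PP^{n-1})^*$ have positive codimensions with sum at most $n-2$. The incident pairs in $Y_1\times Y_2$ represent a multiple of a Schubert class of $F(1,n-1;n)$. Here $r=2$.

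A free correspondence with $r=0$ is a single extremal variety, such as the variety of lines on a smooth quadric threefold, which has class $4\sigma_{2,1}$ in $G(2,5)$.
\end{Ex}

Our main result says that correspondences of bounded degree account for all extremal subvarieties, however large the multiple.

\begin{Thm}\label{main}
There is an integer $N$, depending only on $G$, with the following property. Let $Z\subset G/P$ be an irreducible subvariety of class $m\sigma_v$, for any $m\geq1$. Then there exist
\begin{itemize}
\item a free correspondence $\Omega\subset G/P\times M_1\times\dots\times M_r$ of type $v$, where $r\leq\operatorname{rank}G$, $M_a\subset\PP^N$, and the degrees of $\Omega$ and of the $M_a$ are at most $N$; and
\item irreducible subvarieties $Y_a\subset M_a$ of dimension $d_a$, with $Y_a\not\subset\operatorname{Sing}M_a$,
\end{itemize}
such that a component of $\Omega\cap(G/P\times Y_1\times\dots\times Y_r)$ maps birationally onto $Z$.
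\end{Thm}

The correspondences in the theorem lie in finitely many algebraic families. By Definition \ref{free}(2), the extremal subvarieties of type $v$ are \emph{exactly} the components of codimension $\ell(v)$ of their transforms. The $Y_a$ are subject to no differential equation and to no condition relating one to another. The proof does not give an explicit value of $N$ or list the correspondences, and it concerns algebraic subvarieties rather than analytic germs.

\subsection{Chow varieties}
The amount of freedom can be read off from the root system. Let $E:=\{i\mid s_iv<v\}$. These nodes correspond to the essential roots of \cite{LSY}.

\begin{Def}\label{delta}
For $i\in E$, let $\Theta_i$ be the smallest subset of $\Phi^+$ that is closed under addition of roots and contains every positive root $\gamma\neq\alpha_i$ with $\ell(s_\gamma s_iv)\leq\ell(v)$. Set
$$\delta_i:=|\Phi^+\setminus\Theta_i|,\qquad \delta(v):=\max_{i\in E}\delta_i.$$
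\end{Def}

Since $\alpha_i\notin\Theta_i$, we have $\delta_i\geq1$. Let $\Chow(m\sigma_v)$ be the variety of effective cycles of class $m\sigma_v$.

\begin{Thm}\label{growth}
There is a constant $\kappa>0$, depending only on $G$, such that for all $m\geq1$,
$$\kappa^{-1}m^{\delta(v)}\leq\dim\Chow(m\sigma_v)\leq\kappa\, m^{\delta(v)}.$$
\end{Thm}

For projective space the exact dimension is known, by Eisenbud and Harris \cite{EH} for curves and by Lehmann \cite{Le} in general. Lehmann also proved the bound $O(m^{k+1})$ for $k$-cycles on any projective variety and characterized the classes that attain this order. Theorem \ref{growth} gives the true exponent, which is often much smaller, for every Schubert class.

\begin{Cor}\label{quasi}
In Theorem \ref{main} one can take $d_a\leq\delta(v)-1$ for all $a$. Every extremal subvariety of type $v$ is swept out by a family of subvarieties of bounded degree with at most $\sum_{i\in E}(\delta_i-1)$ parameters. Arbitrarily large multiples of $\sigma_v$ have irreducible representatives if and only if $\delta(v)\geq2$.
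\end{Cor}

\subsection{The method}
To an extremal variety we attach one hypersurface for each $i\in E$, in the spirit of the Chow form and the Chow--Lam form \cite{PS}. Each hypersurface is fibred in subvarieties of bounded degree, by the multiplicity argument of Nadel \cite{Na}, Campana \cite{Ca} and Ein, K\"uchle and Lazarsfeld \cite{EKL}. The bases of these fibrations are the $Y_a$. The main difficulty is to show that they can be moved, and moved independently. For this we use the shape of the Dynkin diagram, together with a lifting lemma whose first step goes back to the method of foci of Chiantini and Ciliberto \cite{CC}. The lower bound in Theorem \ref{growth} extends the construction of representatives as divisors on Schubert varieties in \cite{CR}.

\subsection*{Organization of the paper}
In \S\ref{prelim}, we fix notation and collect results on boundedness. In \S\ref{hyper}, we introduce the Chow hypersurfaces. In \S\ref{chow}, we prove Theorem \ref{growth}. In \S\ref{structure}, we prove Theorem \ref{main} and Corollary \ref{quasi}.

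\section{Preliminaries}\label{prelim}
In this section, we set up the notation for Schubert varieties and the language of bounded sequences.

\subsection{Schubert varieties}
Put $X=G/B$ and fix a projective embedding. For $x=gB$ and $u\in W$, let $\Sigma^\circ_u(x)=gBuB/B$, and let $\Sigma_u(x)$ be its closure. It has dimension $\ell(u)$, and $x'\in\Sigma_u(x)$ if and only if $x\in\Sigma_{u^{-1}}(x')$. We call $\Sigma_{s_i}(x)$ the \emph{$i$-line} through $x$. The $i$-lines are the fibres of a $\PP^1$-bundle $p_i$. By \cite{BGG}, $p_i^*p_{i*}\sigma_v$ equals $\sigma_{vs_i}$ if $vs_i<v$ and is zero otherwise.

Let $c\in X$ be general. By Kleiman's theorem \cite{Kl}, $\Sigma_u(c)$ meets a given subvariety $A$ properly. If $\codim A=\ell(u)$, the number of intersection points is the coefficient of $\sigma_u$ in $[A]$. The variety $X^v:=\overline{B^-vB}/B$ meets $\Sigma_u(c)$ if and only if $u\geq v$.

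For $A\subset X$ closed and irreducible, the set $A\cdot u:=\bigcup_{x\in A}\Sigma_u(x)$ is closed and irreducible. We have $(A\cdot u)\cdot u'=A\cdot(u*u')$, where $*$ is the Demazure product. The rule $v\circ s:=\min\{v,vs\}$ for simple reflections $s$ extends to a right action of $(W,*)$ on $W$. The element $a=v\circ u$ is always a \emph{prefix} of $v$, meaning that $\ell(v)=\ell(a)+\ell(a^{-1}v)$.

Let $P_i\supset B$ be the maximal parabolic subgroup whose Weyl group is generated by the $s_j$ with $j\neq i$, and let $w_i$ be the longest element of that Weyl group.

The tangent bundle of $X$ is filtered by the height of roots. The Lie bracket of vector fields respects this filtration, and any $g\in G$ identifies the associated graded Lie algebra at $gB$ with $\mathfrak n^-=\bigoplus_{\gamma>0}\C e_{-\gamma}$ \cite[\S3.1]{CS}. In particular, a local holomorphic function that is constant along the $l$-lines for every $l$ is constant.

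\subsection{Fibrations with bounded fibres}
Let $V$ be an irreducible projective variety with a morphism to projective space that is generically finite onto its image. We measure degrees on $V$ by the pull-back $H$ of the hyperplane class. A \emph{covering family} is an irreducible family of irreducible subvarieties whose union is dense. A \emph{fibration} is a dominant rational map with irreducible general fibre. It \emph{contracts} a family if it is constant on the general member.

The next lemma is essentially known \cite{Na,Ca,EKL}. We include a proof because we need it for singular $V$ and for curves of any genus.

\begin{Lem}\label{nadel}
Suppose that $\dim V\leq n$. Any finite set of covering families with members of degree at most $b$ is contracted by a fibration whose general fibre has degree at most $(nb)^n$.
\end{Lem}

\begin{proof}
Cutting by general hyperplanes, we may assume that the members are curves. Starting from a general point $x$, form chains by choosing a general curve of one of the families through $x$, then a general point on it, and so on. Among the irreducible families of such chains, take one whose end points fill a subvariety $F(x)$ of the largest dimension. A link that does not enlarge the locus of end points can be omitted, so at most $n$ links are needed. By maximality, chains starting from a general $x'\in F(x)$ stay in $F(x)$, and therefore $F(x')=F(x)$. Thus the $F(x)$ are the fibres of a fibration that contracts the families (compare \cite[IV.4]{Ko}).

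Let $F$ be a general fibre, and let $A_j(x)\subset H^0(F,tH)$ be the space of sections of multiplicity at least $j$ at $x$. We claim that $A_j(x)\subset A_{j-tb}(x')$ when $x,x'$ are general points on a general curve of one of the families.

Let $\tau$ be local coordinates at a general point of the variety of triples $(C,x,f)$ with $x\in C\subset F$ and $f\in A_j(x)$. Let $\mu$ be the multiplicity of $(\tau,p)\mapsto f_\tau(p)$ along $J=\{(\tau,p)\mid p\in C_\tau\}$. Since $J$ dominates $F$, the $\tau$-directions span the normal space of $J$ at a general point. Hence some derivative of order $\mu$ in $\tau$ does not vanish on $J$. For general fixed $\tau$, this derivative is a section of $tH$ that is nonzero on $C_\tau$ and has multiplicity at least $j-\mu$ at $x_\tau$. So $j-\mu\leq tb$, which proves the claim.

Following a chain, we get $A_{ntb+1}(x)=0$ for general $x$. Hence $h^0(F,tH)\leq\binom{ntb+\dim F}{\dim F}$, and the lemma follows on letting $t\to\infty$.
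\end{proof}

\subsection{Bounded sequences}\label{sequences}
Here and in \S\ref{structure}, all objects depend on an index $\nu=1,2,\dots$, which we suppress. We pass to subsequences freely, and assertions are meant for all large $\nu$.

A closed subset of a fixed projective space is \emph{bounded} if the sum of the degrees of its components is bounded independently of $\nu$. The ground field has characteristic zero and may depend on $\nu$. A bounded variety is cut out by forms of bounded degree, and these can be chosen to generate its ideal at every smooth point. Boundedness is preserved under intersections and projections. It also passes to singular loci, and to the loci where a projection is not smooth or where its fibre dimension jumps.

Let $A$ be irreducible. Among all subsequences, and all bounded irreducible varieties of constant dimension containing $A$, choose one of least dimension. We call it the \emph{hull} $\widehat A$. By B\'ezout's theorem,
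\begin{equation}\label{hull}
\text{every bounded closed set that contains $A$ contains $\widehat A$.}
\end{equation}
In particular, the generic point of $A$ avoids any bounded proper closed subset of $\widehat A$, such as its singular locus. Hulls also commute with projections. They are Zariski closures in an ultraproduct, as used for instance in \cite{BGT}.

\begin{Lem}\label{maximal}
Let $V\to X$ be generically finite, with $V$ irreducible. Along a subsequence, $V$ has a fibration with bounded general fibre that contracts every covering family with bounded members.
\end{Lem}

\begin{proof}
Among all subsequences and all fibrations with bounded general fibre, choose one whose base has the least dimension. If it did not contract some bounded covering family, Lemma \ref{nadel}, applied to that family and to the fibres, would give a smaller base.
\end{proof}

We call this the \emph{maximal fibration}. It is unique and depends only on the extension $\C(V)/\C(X)$.

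\section{Chow hypersurfaces}\label{hyper}
In this section, we attach hypersurfaces to an extremal subvariety of $X$, and we show that their existence characterizes extremality.

\begin{Lem}\label{tube}
Let $Z\subset X$ be irreducible of class $m\sigma_v$, and let $a=v\circ u$. Then $Z\cdot u$ has class $m'\sigma_a$ with $m'\leq m$. Moreover $Z\cdot u=Z\cdot(v^{-1}a)$ and $u\geq v^{-1}a$.
\end{Lem}

\begin{proof}
We have $Z\cdot s_j=p_j^{-1}p_j(Z)$. If $vs_j>v$, then $p_{j*}[Z]=0$, so $Z$ is a union of $j$-lines and $Z\cdot s_j=Z$. Otherwise $p_j|_Z$ is generically finite, of degree $e$ say, and $[Z\cdot s_j]=(m/e)\sigma_{vs_j}$. Now follow a reduced word for $u$. The letters that change the variety form a reduced word for $v^{-1}a$.
\end{proof}

In particular, pull-back identifies the effective cycles of class $m\sigma_v$ on $G/P$ with those on $X$.

\begin{Def}
For $i\in E$, let $U_i:=\{u\in W\mid v\circ u=s_i\}$ and $u_i:=v^{-1}s_i$. The $i$-th \emph{Chow hypersurface} of $Z$ is $D_i:=Z\cdot u_i$.
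\end{Def}

By Lemma \ref{tube}, $u_i$ is the least element of $U_i$, and $D_i=Z\cdot u$ for every $u\in U_i$. So for each such $u$, the $\Sigma_u(z)$ with $z\in Z$ form a covering family of $D_i$. The hypersurface $D_i$ is pulled back from $G/P_i$, and it meets a general $i$-line in $e_i\leq m$ points. Note also that $U_i*w_i\subset U_i$.

\begin{Prop}\label{criterion}
Let $A\subset X$ be closed and irreducible, with $A\cdot u\neq X$ for all $i\in E$ and $u\in U_i$. Then $\codim A\geq\ell(v)$. If equality holds, then $A$ is extremal of type $v$.
\end{Prop}

\begin{proof}
Let $w\not\geq v$. Then $X^v\cdot w^{-1}\neq X$, so $a:=v\circ w^{-1}\neq1$. Choose $i$ with $s_ia<a$. Since $a$ is a prefix of $v$, we have $i\in E$. The element $u=w^{-1}*(a^{-1}s_i)$ lies in $U_i$, so $A\cdot w^{-1}\subset A\cdot u\neq X$. Thus $A$ misses a general $\Sigma_w(c)$. It follows that only classes $\sigma_w$ with $w\geq v$ occur in $[A]$.
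\end{proof}

\begin{Lem}\label{leaf}
Suppose that a fibration $q$ of $D_i$ contracts the family $\{\Sigma_u(z)\}_{z\in Z}$ for every $u\in U_i$. Then its general fibre has dimension at least $|\Theta_i|$. Equivalently, its base has dimension at most $\delta_i-1$.
\end{Lem}

\begin{proof}
Put $v'=s_iv$. Take a general pair $(x,z)$ with $z\in Z\cap\Sigma^\circ_{v'}(x)$, so that $x$ is general in $D_i$. Write $x=gB$ and $z=gv'B$.

Let $\gamma\neq\alpha_i$ be a positive root with $\ell(s_\gamma v')\leq\ell(v)$. A reduced word for $s_\gamma v'$ gives one for $v'$ by deleting a letter if $s_\gamma v'>v'$. Otherwise $\gamma$ is an inversion of $v'$. In both cases $\gamma=a\alpha_j$ for a prefix $a$ of $v'$ and some $j$. Since $s_i\gamma>0$, we have $(s_ia)\circ s_j=s_ia$. Hence
$$u:=(v'^{-1}a)*s_j*a^{-1}\in U_i.$$
The point $gaB$ lies in $\Sigma_{v'^{-1}a}(z)$, and $g\exp(te_{-\gamma})aB$ lies on the $j$-line through it. So the curve $g\exp(te_{-\gamma})B$ lies in $\Sigma_u(z)$, and $g\cdot e_{-\gamma}\in\ker dq_x$.

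The distribution $\ker dq$ is closed under brackets. At the general point $x$, its associated graded for the height filtration is therefore a subalgebra of $\mathfrak n^-$. This subalgebra contains all the $e_{-\gamma}$ above, and hence contains $e_{-\gamma}$ for every $\gamma\in\Theta_i$.
\end{proof}

\section{Chow varieties of Schubert classes}\label{chow}
In this section, we prove Theorem \ref{growth}. We first compute the exponent in type A.

\begin{Ex}
Let $G=SL(n)$ and $w=v^{-1}\in S_n$, so that $E=\{i\mid w(i)>w(i+1)\}$. Let $p$ be the number of consecutive entries immediately to the left of position $i$ that are smaller than $w(i+1)$. Let $p'$ be the number of consecutive entries immediately to the right of position $i+1$ that are larger than $w(i)$.

The generators of $\Theta_i$ are the inversions and the Bruhat covers of $ws_i$, other than $\alpha_i$. So $\epsilon_a-\epsilon_b\notin\Theta_i$ exactly when $i-p\leq a\leq i<b\leq i+1+p'$, and $\delta_i=(p+1)(p'+1)$. For example, $\delta=d+1$ for a $d$-plane in projective space, and $\delta=k(n-k)$ for the divisor class of $G(k,n)$.
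\end{Ex}

\begin{proof}[Proof of Theorem \ref{growth}]
We may work on $X$.

\smallskip\noindent\underline{Lower bound.}
Fix $i\in E$ and put $v'=s_iv$. Let $N^-$ be the unipotent radical of $B^-$, and let $N_\Theta\subset N^-$ be the subgroup with roots $-\Theta_i$. It contains the stabilizer of $v'B$ in $N^-$. So the open cell $N^-v'B/B$ of $X^{v'}$ maps onto $N^-/N_\Theta\cong\mathbb A^{\delta_i}$. For a general polynomial $f$ of degree at most $k$ on this affine space, let $Z_f\subset X^{v'}$ be the closure of the preimage of $\{f=0\}$.

Let $\ell(w)=\ell(v)$ and let $g\in N^-$ be general. The intersection $X^{v'}\cap\Sigma_w(gB)$ is empty unless $w=s_\gamma v'$ for some $\gamma>0$. In that case it consists of the affine line $g\exp(\C e_{-\gamma})v'B$ and the point $gwB$. This point is general in $X^w$, so it is not on $Z_f$. If $\gamma\neq\alpha_i$, the affine line maps to a single general point of $\mathbb A^{\delta_i}$, and so it misses $Z_f$. If $\gamma=\alpha_i$, then $w=v$, and $f$ has at most $\kappa_0k$ zeros on the line, for a constant $\kappa_0$.

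Hence $[Z_f]=m'\sigma_v$ with $m'\leq\kappa_0k$. Taking $k=\lfloor m/\kappa_0\rfloor$, the cycles $Z_f+(m-m')X^v$ form a family of dimension $\binom{k+\delta_i}{\delta_i}-1$. This proves the bound for large $m$. For the remaining $m$, translates of $mX^v$ show that the dimension is positive.

\smallskip\noindent\underline{Upper bound.}
Since $\delta(v)\geq1$, it is enough to bound families of irreducible $Z$. By Proposition \ref{criterion}, $Z$ is a component of
$$\{z\in X\mid\Sigma_u(z)\subset D_i\text{ for all }i\in E,\ u\in U_i\}.$$
So the Chow hypersurfaces determine $Z$ up to finitely many choices. It remains to show that an irreducible family $\mathcal S\subset|L|$ of $i$-th Chow hypersurfaces has dimension $O(m^{\delta_i})$. Here $c_1(L)=e_i\sigma_{s_i}$ with $e_i\leq m$.

By Lemmas \ref{nadel} and \ref{leaf}, each $D\in\mathcal S$ is covered by irreducible varieties $F$ of codimension at most $\delta_i$ in $X$, with degree bounded in terms of $G$. Such $F$ are parametrized by a subscheme of finite type of the Hilbert scheme of $X$. So their spaces of first order deformations have dimension at most some $N_0=N_0(G)$.

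Choose a component of the variety of pairs $F\subset D$ that dominates $\mathcal S$ and whose members cover the general $D=\{f=0\}$. Let $V\subset H^0(X,L)/\C f$ be the tangent space of $\mathcal S$ at $D$. For general $F$, each $h\in V$ lifts to a first order deformation of the pair. This gives a normal field $\xi$ of $F$ with $h|_F=-\xi(f)$. Therefore $\dim V|_F\leq N_0$, and an element of $V$ that vanishes at $N_0$ general points of $F$ vanishes on $F$.

Let $A_1,\dots,A_{N_0}$ be general linear sections of $X$ of dimension $\codim F$. An element of $V$ that vanishes on every $D\cap A_j$ vanishes on the general $F$, and hence on $D$. We conclude that
$$\dim\mathcal S=\dim V\leq\sum_jh^0(A_j,L)=O(m^{\delta_i}).\qedhere$$
\end{proof}

\section{Extremal subvarieties of rational homogeneous spaces}\label{structure}
In this section, we prove Theorem \ref{main}. We begin with two reductions.

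First, we may assume that $G$ is simple. Indeed, the dimensions of the projections of $Z$ to the simple factors of $G/P$ are determined by the ray of $[Z]$, so they are the same as for a Schubert variety. Hence $Z$ is the product of its projections, and these are extremal. A product of free correspondences is free.

Second, if the theorem fails, then there is a sequence $Z_\nu$, with $P$ and $v$ fixed, such that its conclusion fails for $Z_\nu$ with $N=\nu$. So it suffices to construct bounded $\Omega$ and $M_a$ along a subsequence of any given sequence. We use the conventions of \S\ref{sequences}. From now on $\bar Z\subset G/P$ denotes the given variety and $Z\subset X$ its preimage.

\subsection{The parameters}
The variety $I=\{(z,c)\mid z\in Z\cap\Sigma_v^\circ(c)\}$ is irreducible, and it has degree $m$ over $X$ through $c$. Put $K=\C(I)\supset K_0=\C(X)$. Choosing a local branch, we regard elements of $K$ as functions of a general point $c\in X$. For $j\in E$, the variety $\Sigma_v(c)$ does not change when $c$ moves on a $j$-line. Hence $z$ is constant along the $j$-lines.

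For $i\in E$, let
$$\mathcal C_i=\{(x,c)\mid x\in D_i,\ c\in\Sigma_{s_i}(x)\}.$$
This variety is irreducible and has degree $e_i$ over $X$ through $c$. For $(z,c)\in I$, there is a unique point $x_i$ on the $i$-line through $c$ with $z\in\Sigma^\circ_{s_iv}(x_i)$, and it lies on $D_i$. So $K_i:=\C(\mathcal C_i)=K_0(x_i)$ is a subfield of $K$. For $S\subset E$, let $K_S$ be the compositum of $K_0$ and the $K_i$ with $i\in S$. We may assume that each degree $[K_iK_S:K_S]$ is either constant or tends to infinity.

Let $E_\infty=\{i\in E\mid e_i\to\infty\}$. For $i\in E_\infty$, let $q_i$ be the maximal fibration of $\mathcal C_i$, and let $d_i$ be the dimension of its base. We have $d_i\geq1$, since $\mathcal C_i$ is not bounded. The fibre of $q_i$ through the generic point maps onto a bounded irreducible subvariety of $X$ of codimension $d_i$. Let
$$y_i\in\PP^N(K_i)$$
be the Chow point of that subvariety, where $\PP^N$ is a fixed projective space containing the relevant Chow varieties. We write $\Lambda_y\subset X$ for the support of the cycle with Chow point $y$. Near a general point $c$, the level set of $y_i$ through $c$ is $\Lambda_{y_i(c)}$. So the closure $Y_i\subset\PP^N$ of the image of $y_i$ has dimension $d_i$.

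\begin{Lem}\label{param}
Let $i\in E_\infty$.
\begin{enumerate}
\item The point $y_i$ depends only on the image of $x_i$ in $G/P_i$. It is constant along the $l$-lines if $l$ is not adjacent to $i$ in the Dynkin diagram.
\item The point $y_i$ depends only on the image of $z$ in $G/P$, and $\Sigma_{u*s_i}(z)\subset\Lambda_{y_i}$ for all $u\in U_i$.
\item $d_i\leq\delta_i-1$.
\end{enumerate}
\end{Lem}

\begin{proof}
The fibres of the map $\mathcal C_i\to G/P_i$ given by $x$ are bounded and irreducible, so $q_i$ contracts them. If $l$ is not adjacent to $i$, the image in $G/P_i$ of the $i$-line through $c$ does not change when $c$ moves on an $l$-line. This proves (1).

For $u\in U_i$, the preimages in $\mathcal C_i$ of the varieties $\Sigma_u(z)\subset D_i$ form a bounded covering family, so $q_i$ contracts them. The member indexed by $z$ contains $(x_i,c)$ and has image $\Sigma_{u*s_i}(z)$ in $X$. Let $w_P$ be the longest element of $W_P$. For $u=w_P*u_i\in U_i$, this member depends only on the image of $z$ in $G/P$. This proves (2), and (3) follows from Lemma \ref{leaf}.
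\end{proof}

The next lemma recovers $x_j$, up to three choices, from a single function.

\begin{Lem}\label{polar}
Let $S\subset E_\infty$, and let $\phi\in K$ be algebraic over $\C(y_i\mid i\in S)$. If $\phi$ is not constant along the $l$-lines, then $l$ has a neighbour in $S$. If $l$ has exactly one neighbour $j$ in $S$, then
$$[K_j(\phi):K_0(\phi)]\leq3.$$
In particular, this inequality holds for every nonconstant $\phi\in K$ that is algebraic over $\C(y_j)$.
\end{Lem}

\begin{proof}
The differential $d\phi$ is a linear combination of the differentials of the coordinates of the $y_i$, $i\in S$. So the first claim follows from Lemma \ref{param}(1).

By Lemma \ref{param}(2), all these functions are constant along the $j$-lines. Any such function $\psi$ is pulled back by $p_j$, so it extends to a neighbourhood of the whole $j$-line $L$ through $c$. Differentiate $\psi$ along the $l$-line through each point of $L$. The result is a section $\beta(\psi)$ of a line bundle on $L$ of degree $-\langle\alpha_l,\alpha_j^\vee\rangle\leq3$, and it depends linearly on $d\psi(c)$.

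For a coordinate $\psi$ of $y_i$ with $i\in S\setminus\{j\}$, we have $\beta(\psi)=0$. For a coordinate $\psi$ of $y_j$, the section $\beta(\psi)$ vanishes at $x_j$. Indeed, the $l$-line through $x_j$ lies in $D_j$ and has constant image in $G/P_j$, so $y_j$ is constant along it. Hence $\beta(\phi)$ is a nonzero binary form of degree at most $3$ that vanishes at $x_j$. Its coefficients lie in $K_0(\phi)$, because this field contains the derivatives of $\phi$.
\end{proof}

\subsection{Independence}
Number the nodes so that $1,\dots,r\in E_\infty$ and $y_1,\dots,y_r$ are the distinct points among the $y_i$. In this subsection, we show that none of the fields $K_1,\dots,K_r$ has bounded degree over the others.

\begin{Lem}\label{algebraic}
Let $i\in E_\infty$ and $S\subset E_\infty$. If $[K_iK_S:K_S]$ is bounded, then $y_i$ is algebraic over $\C(y_j\mid j\in S)$.
\end{Lem}

\begin{proof}
On a model of $K_iK_S$, let $F$ be the component, through a general point, of a fibre of $(y_j)_{j\in S}$. Its image in $X$ is a component of $\bigcap_j\Lambda_{y_j}$, and so is bounded. The degree of $F$ over its image is at most $[K_iK_S:K_S]$ times the product of the degrees of the fibres of the $q_j$ over the $\Lambda_{y_j}$. So $F$ is bounded. The images of the varieties $F$ in $\mathcal C_i$ are therefore contracted by $q_i$.
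\end{proof}

\begin{Lem}\label{monodromy}
If $G$ is simply laced, then the monodromy group of $\mathcal C_i\to X$ is the full symmetric group $S_{e_i}$.
\end{Lem}

\begin{proof}
Let $\Pi$ be the normal subgroup generated by the transpositions in the monodromy group. Its orbits are the sheets of an intermediate cover $X'\to X$, which we take to be finite and normal. We claim that $X'$ splits over a general $l$-line, for every $l$.

If $l$ is not adjacent to $i$, then $\mathcal C_i$ itself splits over such a line. Otherwise, a general $\Sigma_{s_is_ls_i}(c)$ is the flag variety of a plane, and $D_i$ cuts on it the preimage of a reduced plane curve. Over it, $\mathcal C_i$ is the cover given by the line sections of that curve. The monodromy of this cover is the full symmetric group on the points of each component \cite[III.1]{ACGH}. By biduality, a general tangent line to a nonlinear component gives a transposition that fixes the points of all other components. So this monodromy is generated by transpositions and lies in $\Pi$. The claim follows.

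Any prime divisor of $X$ meets a general $l$-line transversally, in a nonempty set, for some $l$. So $X'\to X$ has no branch divisor. As $X$ is smooth and simply connected, $X'=X$. Thus $\Pi$ is transitive, and a transitive group generated by transpositions is the symmetric group.
\end{proof}

\begin{Prop}\label{independent}
Let $1\leq a\leq r$ and $S=\{1,\dots,r\}\setminus\{a\}$. Then $[K_aK_S:K_S]\to\infty$.
\end{Prop}

\begin{proof}
{\bf Case I.} Assume that the Dynkin diagram is a path, and suppose that the degree is bounded. By Lemma \ref{algebraic}, $y_a$ is algebraic over the $y_b$ with $b\in S$. Choose a coordinate $\phi$ of $y_a$ and a node $l$ such that $\phi$ is not constant along the $l$-lines. The node $l$ has at most two neighbours, and $a$ is one of them. By Lemma \ref{polar}, the other one is some $b\in S$, and $[K_aK_b:K_a]\leq3$.

Lemma \ref{algebraic} now shows that $y_b$ is algebraic over $\C(y_a)$. By Lemma \ref{polar} again, $[K_aK_b:K_b]\leq3$, and so $y_a$ is algebraic over $\C(y_b)$. Thus $y_a$ and $y_b$ have the same local level sets. This means that $\Lambda_{y_a}=\Lambda_{y_b}$, a contradiction.

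{\bf Case II.} Otherwise $G$ is simply laced. The subfields $K_1,\dots,K_r$ of $K$ are distinct, since $K_b$ determines $y_b$. By Lemma \ref{monodromy}, their Galois closures over $K_0$ have groups $S_{e_b}$, and we may assume that $e_b\geq7$.

Consider the Galois group of the compositum of the distinct closures. The kernel of its action on one closure acts on each of the others through a nontrivial normal subgroup. Taking iterated commutators of these kernels, we see that the group contains the product of the alternating groups. Fields $K_b$ with the same closure are fixed by the stabilizers of distinct points, because a subgroup of index $e\geq7$ in $S_e$ is a point stabilizer. Hence $[K_aK_S:K_S]\geq e_a-r+1$.
\end{proof}

\subsection{Lifting}
Let $M_a\subset\PP^N$ be the hull of $Y_a$ over $\C$, and put $\rho_a=\dim M_a-d_a$. The points of $M_a$ are cycles of codimension $d_a$, and those passing through a general point of $X$ form a variety of dimension $\rho_a$. The next proposition shows that $y_a$ lies on no smaller bounded variety, even when the coefficients of the equations are allowed to vary with $c$.

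\begin{Prop}\label{lifting}
Let $K_0\subset K'\subset K$ be a field with $[K'K_a:K']\to\infty$. Then the hull $R$ over $K'$ of the closed point $y_a\in\PP^N_{K'}$ has dimension $\rho_a$.
\end{Prop}

\begin{proof}
Let $\Gamma\subset X\times\PP^N$ be the closure of the locus of the pairs $(c,y_a)$. Its hull $\widehat\Gamma$ maps onto $M_a$ and lies in $\{(c,y)\mid c\in\Lambda_y\}$. By \eqref{hull}, both $M_a$ and the map $\widehat\Gamma\to M_a$ are smooth at a general point $(c,y)$ of $\Gamma$. The fibre through that point is $\Lambda_y$, so $\dim\widehat\Gamma=\dim X+\rho_a$.

Let $\mathcal T\subset X\times\PP^N$ be the closure of the image of $R$. It is irreducible of dimension $\dim X+\dim R$, and $\Gamma\subset\mathcal T\subset\widehat\Gamma$. It suffices to prove that $\mathcal T$ is bounded, for then $\mathcal T=\widehat\Gamma$.

\smallskip\noindent{\bf Step 1.} We show that $\mathcal T$ is covered by components of fibres of $\widehat\Gamma\to M_a$. Take affine coordinates $c_j$ on the big cell of $X$, and affine coordinates $y$ on $\PP^N$. Cramer's rule, applied to equations of bounded degree for $\widehat\Gamma$, gives vector fields
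$$\theta=\sum_jh_j(c,y)\frac{\partial}{\partial c_j}$$
that span the relative tangent bundle of $\widehat\Gamma\to M_a$ near a general point of $\Gamma$. The $h_j$ are polynomials of bounded degree.

The derivations $\partial/\partial c_j$ extend uniquely to finite extensions of $K_0$, so each $\theta$ acts on $K'[y]$. Substituting $y=y_a$ turns $\theta$ into a derivation of $K$ that kills $y_a$. Now let $f\in K'[y]$ have bounded degree and vanish on $R$. Differentiating $f(y_a)=0$ gives $(\theta f)(y_a)=0$. Since $\theta f$ has bounded degree, it vanishes on $R$ by \eqref{hull}. Such $f$ generate the ideal of $R$ at its generic point. So every $\theta$ preserves this ideal and is tangent to $\mathcal T$. This completes Step 1.

\smallskip\noindent{\bf Step 2.} The variety $\mathcal T$ now has two bounded covering families. The first is that of Step 1. The second consists of the components of the general fibres of $\mathcal T\to X$, which have degree at most $\deg R$. Suppose that $\mathcal T$ is not bounded. By Lemma \ref{nadel}, there is a nonconstant $\phi\in\C(\mathcal T)$ that is constant on the general members of both families. Thus $\phi$ is algebraic over $K_0$ and is killed by every $\theta$.

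Pull $\phi$ back to $R$. The field $K'(\phi)$ consists of elements of $K'(R)$ that are algebraic over $K'$, so its degree over $K'$ is at most $\deg R$. It is contained in the local ring of $R$ at the smooth point $y_a$, since that ring is normal. Evaluation at $y_a$ therefore embeds $K'(\phi)$ in $K$, compatibly with the $\partial/\partial c_j$.

The equations $\theta\phi=0$ then say that $\phi\in K$ is constant on the level sets of $y_a$. So $\phi$ is algebraic over $\C(y_a)$. Lemma \ref{polar} gives $[K'K_a:K']\leq3\deg R$, contrary to the hypothesis.
\end{proof}

\begin{Cor}\label{product}
Let $R_a$ be the hull of $y_a$ over $K_0$. Then $\dim R_a=\rho_a\geq1$, and the hull of $(y_1,\dots,y_r)$ over $K_0$ is a component of $R_1\times\dots\times R_r$.
\end{Cor}

\begin{proof}
Proposition \ref{lifting} gives $\dim R_a=\rho_a$. If $\rho_a=0$, then $y_a$ has bounded degree over $K_0$, and Lemma \ref{polar} bounds $e_a$. So $\rho_a\geq1$.

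Let $V_a\subset R_1\times\dots\times R_a$ be the hull of $(y_1,\dots,y_a)$ over $K_0$. By \eqref{hull}, $V_a$ maps onto $V_{a-1}$, and its fibre over $(y_1,\dots,y_{a-1})$ has the generic dimension. This fibre is a bounded closed set over $K'=K_{\{1,\dots,a-1\}}$, and it contains $y_a$. By Propositions \ref{independent} and \ref{lifting}, its dimension is at least $\rho_a$. Hence $\dim V_r\geq\sum_a\rho_a$.
\end{proof}

\subsection{The correspondence}
We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{param}(2), $(y_1,\dots,y_r)$ is a rational map on $\bar Z$. Let $\widetilde Z\subset G/P\times\prod_aY_a$ be the closure of its graph, and let $\Omega\subset G/P\times\prod_aM_a$ be the hull of $\widetilde Z$. Then $\Omega$ and the $M_a$ are bounded, $0<d_a<\dim M_a$, and $Y_a\not\subset\operatorname{Sing}M_a$. Let $\Omega'$ be the preimage of $\Omega$ in $X\times\prod_aM_a$. For $i\in E_\infty$, let $a(i)\leq r$ be the index with $y_i=y_{a(i)}$. We check the three conditions of Definition \ref{free}.

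\smallskip\noindent\underline{Condition (2).}
Every $(z,\eta_1,\dots,\eta_r)\in\Omega'$ satisfies, for all $i\in E$ and $u\in U_i$,
\begin{equation}\label{incidence}
\Sigma_u(z)\subset D_i\quad\text{if }i\notin E_\infty,\qquad
\Sigma_{u*s_i}(z)\subset\Lambda_{\eta_{a(i)}}\quad\text{if }i\in E_\infty.
\end{equation}
Indeed, these conditions define a bounded closed set. It is pulled back from $G/P\times\prod_aM_a$, because $w_P*U_i\subset U_i$. Its image contains $\widetilde Z$ by Lemma \ref{param}(2), so \eqref{hull} applies.

For $\eta\in M_{a(i)}$, put
$$\Lambda_\eta^{(i)}=\{x\in X\mid\Sigma_{w_i*s_i}(x)\subset\Lambda_\eta\}.$$
This set has smaller dimension than $\Lambda_\eta$. Otherwise, it would contain a component $A$ of $\Lambda_\eta$, and then $A\cdot w_i\cdot s_i=A$. So $A$ would be a union of $l$-lines for every $l$, which forces $A=X$.

Now let $Y_a'\subset M_a$ be any closed subsets of pure dimension $d_a$. For $i\in E_\infty$, the closed set
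$$J_i(Y')=\{(x,\eta)\mid\eta\in Y'_{a(i)},\ x\in\Lambda^{(i)}_\eta\}$$
has dimension at most $\dim X-1$. Let $A\subset X$ be the preimage of a component of $\Omega(Y_1',\dots,Y'_r)$, and let $u\in U_i$. If $i\notin E_\infty$, then $A\cdot u\subset D_i$. If $i\in E_\infty$, then \eqref{incidence} for $u*w_i$ shows that $A\cdot u$ lies in the projection of $J_i(Y')$ to $X$. In both cases $A\cdot u\neq X$, and condition (2) follows from Proposition \ref{criterion}.

\smallskip\noindent\underline{Condition (3).}
The set
$$Q=\{(c,\eta)\mid(z,\eta)\in\Omega'\text{ for some }z\in\Sigma_v(c)\}\subset X\times\textstyle\prod_aM_a$$
is closed and bounded, and its generic fibre over $X$ contains $(y_1,\dots,y_r)$. By \eqref{hull} and Corollary \ref{product}, its fibre over a general $c$ contains a product of closed subsets of the $M_a$, of dimensions $\rho_a$. If each $Y_a'$ is a complete intersection of ample divisors, then $\prod_aY_a'$ meets this product. So the preimage of $\Omega(Y_1',\dots,Y_r')$ in $X$ meets a general $\Sigma_v(c)$, and it has a component of codimension at most $\ell(v)$. Together with (2), this gives (3).

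\smallskip\noindent\underline{Condition (1).}
From the description of $Q$ we get $\dim\Omega'+\ell(v)\geq\dim Q\geq\dim X+\sum_a\rho_a$. That is,
\begin{equation}\label{lower}
\dim\Omega\geq\dim\bar Z+\sum_a\rho_a.
\end{equation}
Let $A$ be a component of $\Omega\cap(G/P\times\prod_aY_a)$ that contains $\widetilde Z$. By (2), its image in $G/P$ is $\bar Z$. For general $z\in Z$, the variety $\Sigma_{u_a}(z)$ contains a general point $x$ of $D_a$. By \eqref{incidence}, any point of $A$ over the image of $z$ satisfies $(x,\eta_a)\in J_a(Y)$. Since $\dim J_a(Y)\leq\dim D_a$, this leaves finitely many choices for each $\eta_a$. Hence $\dim A=\dim\bar Z$, and $A=\widetilde Z$.

Thus $\widetilde Z$ is a component of the intersection, and it maps birationally onto $\bar Z$. Its general point lies over the smooth locus of $\prod_aM_a$, in which $\prod_aY_a$ has codimension $\sum_a\rho_a$. Therefore $\dim\widetilde Z\geq\dim\Omega-\sum_a\rho_a$. So equality holds in \eqref{lower}, which is condition (1).
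\end{proof}

\begin{proof}[Proof of Corollary \ref{quasi}]
The factors $M_a$ are attached to distinct nodes $a\in E$, and $1\leq d_a\leq\delta_a-1$ by Lemma \ref{param}(3). The components of a general fibre of $\widetilde Z$ over its image in $\prod_aY_a$ are components of a fibre of $\Omega\to\prod_aM_a$, so they have bounded degree. This proves the first two statements.

If $\delta(v)=1$, then $r=0$, so $\bar Z=\Omega$ has bounded degree. Conversely, if the irreducible representatives have bounded degree, then $\dim\Chow(m\sigma_v)=O(m)$, and $\delta(v)=1$ by Theorem \ref{growth}.
\end{proof}

\end{document}
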